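\documentclass[11pt]{amsart}

\usepackage{a4wide, amsmath, amsfonts, amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\allowdisplaybreaks[2]
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
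\newcommand{\id}{\mathrm{id}}

\title[Sharp relative entropy estimates with common noise]{Sharp relative entropy estimates for particle systems with common noise and singular kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $N$ particles in mean-field interaction, subject to idiosyncratic and common noise, we prove that the relative entropy between the conditional law of $r$ particles and the tensorized limit is of the optimal order $r^2/N^2$. For bounded measurable kernels on $\R^d$ the bound holds almost surely, on path space, with a deterministic constant. The main result covers the sum of a bounded kernel and a divergence-free $\dot W^{-1,\infty}$ kernel, on $\R^d$ and on the torus, for every interaction strength and every time horizon. On the torus the constant has all moments, and for the Biot--Savart kernel it is uniform in time. Already without common noise, this removes the weak interaction condition in a theorem of S.~Wang. The proof rests on an $L^p$-bound for the $N$-particle relative density with a time-dependent exponent, and it uses no hierarchy.
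\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
We study the interacting particle system
\begin{equation}\label{eq:particles}
\mathrm d X_t^{i} = - \frac{1}{N}\sum_{j=1}^N k(X_t^{i}-X_t^{j}) \Id t + \sigma(t,X_t^{i}) \Id B_t^{i} + \nu(t,X_t^{i}) \Id W_t
\end{equation}
on $E=\R^d$ or $E=\T^d=\R^d/\mathbb Z^d$. Each particle has its own Brownian motion $B^i$, and all of them feel the Brownian motion $W$. For large $N$ the particles become independent only after conditioning on $W$, and the conditional law of one particle approaches the solution $\rho_t$ of a nonlinear stochastic Fokker--Planck equation. We measure this convergence by the relative entropy
\[
H_r(t)=\cH(\rho_t^{r,N}\,|\,\rho_t^{\otimes r}),\qquad 1\le r\le N,
\]
where $\rho^{r,N}_t$ is the conditional law of $(X^1_t,\dots,X^r_t)$ given $W$.

Nikolaev~\cite{Nik24} proved that $\E\sup_{t\le T}H_N(t)\le C$ for $k\in L^2(\R^d)\cap L^\infty(\R^d)$, under divergence conditions on $\sigma$ and $\nu$. By subadditivity this gives the rate $r/N$ for $H_r$. Without common noise, Lacker~\cite{Lac23} showed that the correct rate for bounded kernels is $r^2/N^2$. For the singular kernels of Jabin and Z.~Wang~\cite{JW18}, which include the Biot--Savart kernel, S.~Wang~\cite{Wan24} obtained the rate $r^2/N^2$ when the interaction is weak compared with the diffusion, and he left open whether this restriction can be lifted. We prove the sharp rate for the whole class, with common noise and without the restriction.

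\subsection{Our contribution}
Our main result, Theorem~\ref{thm:main}, concerns kernels
\[
k=k_0+k_1,\qquad k_0\in L^\infty,\qquad k_1=\nabla\cdot V,\quad V\in L^\infty,\quad \nabla\cdot k_1=0,
\]
of arbitrary size. For smooth transport noise and an initial density with Lipschitz logarithm, we show that almost surely
\begin{equation}\label{eq:intro}
\sup_{0\le t\le T}H_r(t)\le \Xi_T\,\frac{r^2}{N^2}\qquad\text{for all }1\le r\le N,
\end{equation}
where the finite random variable $\Xi_T$ depends neither on $r$ nor on $N$. This holds on $\R^d$ and on $\T^d$. On the torus $\Xi_T$ has moments of all orders, and if $k_0=0$ one may take $T=\infty$. In particular, the periodic viscous vortex model satisfies
\[
\E\Big(\sup_{t\ge0}H_r(t)\Big)\le C\,\frac{r^2}{N^2}
\]
at every positive viscosity, with or without transport noise.

Our second result, Theorem~\ref{thm:bounded}, treats bounded measurable kernels on $\R^d$ with Lipschitz coefficients $\sigma,\nu$. Here~\eqref{eq:intro} holds on path space with the deterministic constant $\exp(C\norm{k}_\infty^2T/\delta)-1$, where $\delta$ is the ellipticity constant. This contains the estimate of~\cite{Nik24} and improves its rate. It needs neither $k\in L^2$, nor the divergence conditions, nor any assumption on the initial law. The proof freezes the common noise and then follows Lacker's argument. Proposition~\ref{prop:optimal} shows that the order $r^2/N^2$ cannot be improved in either setting.

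The main result needs a different method. For singular kernels, the hierarchy of~\cite{Wan24} bounds the entropy production of $r$ particles by the Fisher information of $r+1$ particles, and it closes only if the coefficient of the latter is small. We instead prove that $F=\rho^{N,N}/\rho^{\otimes N}$ is bounded in $L^{p(t)}(\rho^{\otimes N})$, together with the associated dissipation, uniformly in $N$. The exponent $p(t)>1$ decreases in time, and this decrease pays for the interaction. We then cut half of the particles into blocks of size $r$. Averaging over the blocks turns the interaction with the other half into a degenerate sum, which the global bound controls at order $r/N$. What remains involves only the one-particle marginal, and that marginal satisfies a closed estimate.

Some questions remain open. For singular kernels on $\R^d$ we do not prove that $\Xi_T$ is integrable when $\nu\ne0$, and our assumption on the initial density allows exponential and polynomial tails but not Gaussian ones. We consider only independent initial positions.

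\subsection{Related literature}
For Lipschitz kernels, conditional propagation of chaos was proved by Coghi and Flandoli~\cite{CF16}. Huang~\cite{Hua23} studied it by a change of measure conditionally on the common noise. Besides~\cite{Nik24}, the closest work with common noise is by Shao and Zhao~\cite{SZ24}. They treat vortices with random intensities on $\T^2$ and bound the full entropy by $\exp(C\int_0^T(1+\norm{\rho_t}_{H^4}^2)\Id t)$. For equal intensities, Theorem~\ref{thm:main} improves the resulting rate $r/N$, and gives a constant that is integrable and uniform in time.

Without common noise, the rate $r/N$ for the kernels above is due to Jabin and Z.~Wang~\cite{JW18}. For the vortex model it was made uniform in time in~\cite{GLM25} and extended to the plane in~\cite{FW23}. Lacker's sharp rate was developed further in~\cite{LLF23,Han22,HCR25,AL26}. The closest result to ours is~\cite[Theorem~1]{Wan24}, which gives the sharp rate on $\T^d$ for $\sigma=\sqrt2\,I$ and $\norm V_\infty<1$. It also allows correlated initial data and gives decay in time when $k_0=0$, which we do not address. For vortices of arbitrary strength, \cite[Theorem~2]{Wan24} gives the order $N^{-2}$ for fixed $r$ and short times.

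Several ideas used below have precedents. Differentiating an $L^p$-norm along a moving exponent goes back to Gross~\cite{Gro75}. R\'enyi bounds for Gibbs measures of mean-field systems appear in~\cite{Zha26,WZ26}. Duerinckx and Jabin~\cite{DJ25} control correlations for square-integrable kernels through linearized correlation functions. In~\cite{VPFP26}, an inequality for exchangeable laws is used to compare an $r$-marginal with the product of the first marginals, in total variation, at order $rN^{-1+\epsilon}$. The martingale proof of the exponential law of large numbers comes from~\cite{LLN20}. Self-normalized sums are studied in~\cite{PKL04}, and our random time partition is modelled on~\cite{CLL13}.

\smallskip
\noindent\textbf{Organization of the paper:}
Section~\ref{sec:setting} contains the assumptions, the notions of solution and the standard inequalities we use. In Section~\ref{sec:apriori} we bound $\nabla\log\rho$ for mollified data. Section~\ref{sec:smooth} proves the sharp entropy estimate for such data, and Section~\ref{sec:stability} removes the mollification. Bounded kernels and optimality are treated in Section~\ref{sec:bounded}. The appendix contains a moment bound for self-normalized sums.

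\section{Setting}\label{sec:setting}
Points of $E^r$ are written $x=(x_1,\dots,x_r)$, and $\nabla_i$ is the gradient in $x_i$. The divergence of a matrix field is $(\nabla\cdot V)_\alpha=\sum_\beta\partial_\beta V_{\alpha\beta}$. The constant $C$ may change from line to line.

\subsection{Probability setting}
The processes $B^i$ and $W$ are independent $(\cF_t)$-Brownian motions of dimensions $m$ and $\tilde m$. The initial positions are $\cF_0$-measurable and independent, with law $\rho_0$. The limit of~\eqref{eq:particles} is the conditional McKean--Vlasov equation
\begin{equation}\label{eq:MV}
\mathrm dY_t=-(k*\rho_t)(Y_t)\Id t+\sigma(t,Y_t)\Id B_t+\nu(t,Y_t)\Id W_t,\qquad \rho_t=\mathrm{Law}(Y_t\,|\,\cF^W_t).
\end{equation}
Solutions are understood in the weak sense. At time $t$, conditioning on $\cF_t^W$ is the same as conditioning on the whole path $W$. We write $\rho^N=\rho^{N,N}$.

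Sections~\ref{sec:apriori}--\ref{sec:stability} use the first of the following assumptions, and Section~\ref{sec:bounded} uses the second.

\begin{assumption}[Singular kernels]\label{ass:S}
Let $E=\R^d$ or $E=\T^d$.
\begin{enumerate}
\item $k=k_0+k_1$ with $k_0\in L^\infty$, $k_1=\nabla\cdot V$, $V\in L^\infty$ and $\nabla\cdot k_1=0$. The term $j=i$ is omitted in~\eqref{eq:particles}.
\item $\sigma,\nu\in C_b^\infty(E)$ do not depend on time, and $\sigma\sigma^{\mathrm T}\ge\delta I$ for some $\delta>0$.
\item The columns of $\nu$ are divergence free, and $\nabla\cdot(\sigma\sigma^{\mathrm T})=\nabla\cdot(\nu\nu^{\mathrm T})=0$.
\item $\rho_0$ is a positive probability density and $\log\rho_0$ is Lipschitz.
\end{enumerate}
\end{assumption}

\begin{assumption}[Bounded kernels]\label{ass:B}
Let $E=\R^d$. The functions $k,\sigma,\nu$ are bounded and Borel, $\sigma$ and $\nu$ are Lipschitz in space uniformly in time, and $\sigma\sigma^{\mathrm T}\ge\delta I$ for some $\delta>0$. The initial law $\rho_0$ is arbitrary.
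\end{assumption}

\begin{remark}
The conditions in Assumption~\ref{ass:S}(3) are those of~\cite{Nik24}. The condition on $\nu\nu^{\mathrm T}$ only serves to identify the It\^o and Stratonovich integrals against $W$. It can be dropped if the common noise is taken in the Stratonovich sense. The Biot--Savart kernel $k(z)=z^\perp/(2\pi|z|^2)$ satisfies (1) with $k_0=0$ and $V=k\otimes z$. Its periodic version also satisfies (1) with $k_0=0$; see~\cite{JW18,Wan24}.
\end{remark}

\subsection{Basic definitions and inequalities}
The relative entropy is $\cH(\mu|\mu')=\int\log(\mathrm d\mu/\mathrm d\mu')\Id\mu$ if $\mu\ll\mu'$, and $+\infty$ otherwise. It is jointly lower semicontinuous for weak convergence and decreases under measurable maps. It satisfies Pinsker's inequality $\norm{\mu-\mu'}_{L^1}^2\le2\cH(\mu|\mu')$ and
\begin{equation}\label{eq:DV}
\int f\Id\mu\le \cH(\mu|\mu')+\log\int e^f\Id\mu'.
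\end{equation}
If $\norm{\eta}_{L^q(\mu')}\le Kq$ for all $q\ge1$, then $\int e^{|\eta|/(2eK)}\Id\mu'\le2$, and therefore
\begin{equation}\label{eq:subexp}
\int|\eta|\Id\mu\le 2eK\big(1+\cH(\mu|\mu')\big).
\end{equation}

Real martingale differences $d_j$ satisfy~\cite[Theorem~2.1]{Rio09}
\begin{equation}\label{eq:Rio}
\Big\|\sum_jd_j\Big\|_q^2\le(q-1)\sum_j\norm{d_j}_q^2,\qquad q\ge2.
\end{equation}
We apply this componentwise to vectors. Let $x_1,\dots,x_r$ be i.i.d. Let $\zeta(x,y)$ be centred in $y$, let $\vartheta(x,y)$ be centred in each variable, and let both be bounded by one. Then, for $q\ge1$,
\begin{equation}\label{eq:LLN}
\Big\|\sum_{j\ne i}\zeta(x_i,x_j)\Big\|_q\le C\sqrt{qr}\quad\text{for each }i,\qquad
\Big\|\sum_{i,j:\,i\ne j}\vartheta(x_i,x_j)\Big\|_q\le Cqr.
\end{equation}
The first bound is~\eqref{eq:Rio} conditionally on $x_i$. For the second, apply~\eqref{eq:Rio} to $d_j=\sum_{i<j}(\vartheta(x_i,x_j)+\vartheta(x_j,x_i))$ and use the first bound for each $d_j$.

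We need two analytic estimates. First, let $f$ be a classical solution of $\partial_tf=A:\nabla^2f+b\cdot\nabla f+h$ on $(t-R^2,t]\times B_R(x)$, where $R\le1$, $\Lambda^{-1}I\le A\le\Lambda I$ and $|\nabla A|+R|b|\le\Lambda$. Then
\begin{equation}\label{eq:grad}
|\nabla f(t,x)|\le C(d,\Lambda)\big(R^{-1}\sup|f|+R\sup|h|\big).
\end{equation}
This follows by scaling and Sobolev embedding from the interior $W^{1,2}_p$-estimate with $p>d+2$, which needs no regularity of $A$ in time~\cite{Kry07}. Second, for $k_1$ as in Assumption~\ref{ass:S} and test functions $f,\varphi$,
\begin{equation}\label{eq:form}
\Big|\int_E f\,k_1\cdot\nabla\varphi\Big|\le C_d\norm V_\infty\norm f_{H^1}\norm\varphi_{H^1}.
\end{equation}
This is a consequence of the div-curl lemma~\cite{CLMS93}; see~\cite{MV06}. On the torus it follows by a partition of unity. The bilinear form in~\eqref{eq:form} is antisymmetric because $\nabla\cdot k_1=0$.

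\subsection{Stochastic partial differential equations}
Let Assumption~\ref{ass:S} hold, and put $a=\frac12\sigma\sigma^{\mathrm T}$ and $u=k*\rho$. The stochastic Fokker--Planck equation and the conditional Liouville equation are
\begin{align}
\mathrm d\rho&=\nabla\cdot(a\nabla\rho+u\rho)\Id t-\nabla\rho\cdot\nu\circ\mathrm dW,\label{eq:FP}\\
\mathrm d\rho^N&=\cL^N\rho^N\Id t-\sum_i\nabla_i\rho^N\cdot\nu(x_i)\circ\mathrm dW,\label{eq:Liouville}
\end{align}
with initial values $\rho_0$ and $\rho_0^{\otimes N}$. Here
\[
\cL^Nf=\sum_i\nabla_i\cdot\Big(a(x_i)\nabla_if+\frac1N\sum_{j\ne i}k(x_i-x_j)f\Big).
\]
By~\eqref{eq:form}, $\cL^N$ is bounded from $H^1(E^N)$ to $H^{-1}(E^N)$.

Let $\phi_t$ be the flow of $\mathrm d\phi_t=\nu(\phi_t)\circ\mathrm dW_t$. It consists of smooth volume-preserving diffeomorphisms. Almost surely, $\phi_t-\id$ and $\phi_t^{-1}-\id$ are bounded in every $C^j_b(E)$, locally uniformly in $t$~\cite[Chapters~10 and~11]{FV10}. We set
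\[
M_T=\sup_{t\le T}\big(\norm{\phi_t-\id}_{C^2_b}+\norm{\phi_t^{-1}-\id}_{C^2_b}\big).
\]
On the torus, the moment estimates for derivatives of flows~\cite[Chapter~4]{Kun90} and Sobolev embedding give
\begin{equation}\label{eq:flow}
\E\sup_{t\le h}\norm{\phi_t-\id}_{C^2}^q\le C_qh^{q/2},\qquad h\le1,\ q\ge2.
\end{equation}

For a function $f$ on $E^r$ put $\tilde f(x)=f(\phi_t(x_1),\dots,\phi_t(x_r))$. Put also
\[
\tilde u=(D\phi_t)^{-1}\,u\circ\phi_t,\qquad \tilde a=(D\phi_t)^{-1}(a\circ\phi_t)(D\phi_t)^{-\mathrm T}.
\]
Then $\nabla\cdot\tilde u=(\nabla\cdot u)\circ\phi_t$. The It\^o--Wentzell formula turns~\eqref{eq:FP} and~\eqref{eq:Liouville} into the random PDEs
\begin{equation}\label{eq:PDE}
\partial_t\tilde\rho=\nabla\cdot(\tilde a\nabla\tilde\rho+\tilde u\tilde\rho),\qquad
\partial_t\tilde\rho^N=\widetilde{\cL^N\rho^N}.
\end{equation}

\begin{definition}\label{def:sol}
A process $\rho$ of probability densities solves~\eqref{eq:FP} if, almost surely and for every $T$, the functions $\log(\rho/\rho_0)$ and $\nabla\log\rho$ are bounded on $[0,T]\times E$, and $\tilde\rho$ is a weak solution of the first equation in~\eqref{eq:PDE}. A process $\rho^N$ solves~\eqref{eq:Liouville} if, almost surely and for every $T$, the function $\tilde\rho^N$ belongs to $C([0,T];L^2)\cap L^2(0,T;H^1)$ and is a weak solution of the second equation.
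\end{definition}

The flow preserves volume and acts on each particle separately. Integrals such as $\int\Phi(\rho)$ and $\int\Phi(\rho^{r,N}/\rho^{\otimes r})\rho^{\otimes r}$ are therefore unchanged by the transformation. Their time derivatives can be computed pathwise, as if $\nu$ were zero.

\section{A priori estimates for the stochastic PDEs}\label{sec:apriori}
Let $J^\epsilon$, $0<\epsilon\le1$, be a standard radial mollifier. In this section and the next, $k_0$, $V$ and $\rho_0$ are replaced by their convolutions with $J^\epsilon$, and the index $\epsilon$ is suppressed. This preserves Assumption~\ref{ass:S}, and it does not increase $\norm{k_0}_\infty$, $\norm V_\infty$ or the Lipschitz constant of $\log\rho_0$.

We fix a probability density $\varpi$ that does not depend on $\epsilon$. On $\T^d$ we take $\varpi=1$. On $\R^d$ we take the convolution of the original initial density with $J^1$. Then $\varpi$ is bounded and $|\nabla^j\varpi|\le C_j\varpi$ for all $j$. Moreover, $\log(\rho_0/\varpi)$ is bounded in $W^{1,\infty}$ uniformly in $\epsilon$.

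\begin{lemma}\label{lem:smooth}
For mollified data, the conditional laws of~\eqref{eq:MV} and~\eqref{eq:particles} have densities that solve~\eqref{eq:PDE} classically. On bounded time intervals, $\tilde\rho/\varpi$ and $\tilde\rho^N/\varpi^{\otimes N}$ are almost surely bounded away from zero and bounded with all their space derivatives.
\end{lemma}

\begin{proof}
The coefficients are Lipschitz, so both systems are well posed, and $u$ has bounded space derivatives of all orders. By the It\^o--Wentzell formula, $\phi_t^{-1}(Y_t)$ and $\phi_t^{-1}(X^i_t)$ solve equations driven only by the idiosyncratic noises. Given $W$, they are diffusions with Fokker--Planck equations~\eqref{eq:PDE}. After division by the weight, these are linear uniformly parabolic equations whose coefficients and initial values have bounded space derivatives of all orders. Linear theory and the maximum principle give the claim.
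\end{proof}

The bounds in Lemma~\ref{lem:smooth} depend on $\epsilon$ and $N$. We use them only to justify differentiation and integration by parts. The next two lemmas are uniform in $\epsilon$.

Write $u=u_0+u_1$ with $u_j=k_j*\rho$. Since $u_1=V*\nabla\rho$ and $\nabla\cdot u=k_0*\nabla\rho$, we have
\begin{equation}\label{eq:beta}
\norm{u_t}_\infty+\norm{\nabla\cdot u_t}_\infty\le C\beta_t,\qquad \beta_t:=1+\norm{\nabla\rho_t}_{L^1}.
\end{equation}
The function $g=\tilde\rho/\varpi$ solves
\begin{equation}\label{eq:g}
\partial_tg=\tilde a:\nabla^2g+b\cdot\nabla g+cg,
\end{equation}
where $b=\nabla\cdot\tilde a+2\tilde a\nabla\log\varpi+\tilde u$ and $c=\varpi^{-1}\nabla\cdot(\tilde a\nabla\varpi+\tilde u\varpi)$.

\begin{lemma}\label{lem:score}
There is a constant $C$, depending only on the original data and on upper bounds for $T$ and $M_T$, such that on $[0,T]$
\[
C^{-1}\le g\le C,\qquad |\nabla g|+|b|+|c|\le C,\qquad\int_0^T\norm{\nabla^2g_t}_{L^2(\varpi)}^2\Id t\le C.
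\]
In particular, $|\nabla\log\rho|\le C$ on $[0,T]\times E$.
\end{lemma}

\begin{proof}
The matrix $\tilde a$ is uniformly elliptic and Lipschitz in space, and $|b|+|c|\le C\beta$ by~\eqref{eq:beta}.

\emph{Step 1.} Let $I=\int|\nabla g|^2g^{-1}\varpi$. The Cauchy--Schwarz inequality gives $\beta\le C(1+\sqrt I)$. Since $\tilde u_1$ is divergence free,
\begin{align*}
\ddt\int g\log g\;\varpi&=-\int\frac{\nabla g\cdot\tilde a\nabla g}{g}\,\varpi-\int\nabla g\cdot(\tilde a\nabla\varpi+\tilde u_0\varpi)+\int g\,\tilde u_1\cdot\nabla\varpi\\
&\le-C^{-1}I+C(1+\sqrt I).
\end{align*}
The entropy on the left is nonnegative and initially bounded, so $\int_0^T\beta^2\Id t\le C$. The maximum principle for~\eqref{eq:g} now gives $C^{-1}\le g\le C$.

\emph{Step 2.} Put $y=\int|\nabla g|^2\varpi$ and test~\eqref{eq:g} with $-\nabla\cdot(\varpi\nabla g)$. Two integrations by parts give
\[
\int\varpi\,\Delta g\;\tilde a:\nabla^2g\ge\sum_\alpha\int\varpi\,\nabla\partial_\alpha g\cdot\tilde a\nabla\partial_\alpha g-C\int\varpi|\nabla g||\nabla^2g|.
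\]
By ellipticity and Young's inequality,
\begin{equation}\label{eq:H1}
y'+C^{-1}\norm{\nabla^2g}_{L^2(\varpi)}^2\le C\beta^2(1+y).
\end{equation}
Gronwall's lemma bounds $y$ and the time integral of $\norm{\nabla^2g}^2_{L^2(\varpi)}$. Since $\beta\le C(1+\sqrt y)$, the coefficients $b$ and $c$ are bounded.

\emph{Step 3.} For $t>1$, the gradient bound is~\eqref{eq:grad} with $R=1$. For $t\le1$, take $R=\sqrt t$ and $f=g-g_0*J^R$. As $g_0$ is Lipschitz, we have $|f(0,\cdot)|\le CR$ and
\[
|\partial_tf-\tilde a:\nabla^2f-b\cdot\nabla f|\le C/R.
\]
The maximum principle gives $|f|\le CR$ on $[0,t]$, and~\eqref{eq:grad} gives $|\nabla f(t,\cdot)|\le C$.
\end{proof}

The entropy estimate of Section~\ref{sec:smooth} is exponential in $\int_0^T\norm{\nabla\log\rho_t}_\infty^2\Id t$. To take expectations we need the following lemma.

\begin{lemma}\label{lem:torus}
Let $E=\T^d$, and let either $T<\infty$, or $T=\infty$ and $k_0=0$. There is a random variable $\Sigma$, not depending on $\epsilon$, such that $\E e^{\alpha\Sigma}<\infty$ for all $\alpha>0$ and
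\[
\int_0^T\norm{\nabla\log\rho_t}_\infty^2\Id t\le C(1+\Sigma).
\]
The constant $C$ is deterministic and does not depend on $\epsilon$.
\end{lemma}

\begin{proof}
All constants in this proof are deterministic. They do not depend on $T$ if $k_0=0$.

\emph{Step 1: bounds that do not involve the flow.} We have
\[
\ddt\int\rho\log\rho\le-\frac\delta4\int\frac{|\nabla\rho|^2}\rho+\frac{\norm{k_0}_\infty^2}\delta,\qquad
\norm{\nabla\cdot u}_\infty\le\norm{k_0}_\infty\norm{\nabla\rho}_{L^1}.
\]
With the maximum principle for~\eqref{eq:PDE}, this gives
\begin{equation}\label{eq:det}
C^{-1}\le\rho\le C\ \text{ up to time }T+1,\qquad\int_0^{T+1}\norm{\nabla\rho_t}_{L^2}^2\Id t\le C.
\end{equation}
Suppose that $k_0=0$, and regard the first equation in~\eqref{eq:PDE} as a linear equation with $u$ given. Its drift is divergence free, so it contracts every $L^p$-norm, and its solutions $\tilde f$ satisfy $\ddt\norm f_{L^2}^2\le-\delta\norm{\nabla f}_{L^2}^2$. The same holds for the adjoint equation, backwards in time. Nash's argument~\cite{Nas58} bounds both evolutions over a unit time interval from $L^1$ to $L^2$. By duality, the forward evolution is bounded from $L^2$ to $L^\infty$. Together with the Poincar\'e inequality, this gives some $\lambda>0$ with
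\begin{equation}\label{eq:decay}
\norm{\rho_t-1}_\infty\le Ce^{-\lambda t}.
\end{equation}
If $k_0\neq0$, we simply put $\lambda=1$.

\emph{Step 2: a partition of time.} Choose $c_d>0$ so small that every diffeomorphism within $C^2$-distance $c_d$ of the identity has an inverse within distance one. Let $\tau_0=0$ and
\[
\tau_{n+1}=\inf\{t\ge\tau_n:\norm{\phi_t\circ\phi_{\tau_n}^{-1}-\id}_{C^2}\ge c_d\}\wedge(\tau_n+1).
\]
By the strong Markov property, the increments $\theta_n=\tau_{n+1}-\tau_n\in(0,1]$ are i.i.d. By~\eqref{eq:flow}, they have negative moments of all orders. On $[0,\tau_1]$, Lemma~\ref{lem:score} gives $|\nabla\log\rho|\le C$.

Let $n\ge1$ and $\tau_n\le T$. On $[\tau_{n-1},\tau_{n+1}]$, define $\tilde\rho$ using the flow $\phi_t\circ\phi_{\tau_{n-1}}^{-1}$. This flow and its inverse are bounded in $C^2$ by a deterministic constant. Hence~\eqref{eq:g} and~\eqref{eq:H1} hold with $g=\tilde\rho$ and deterministic constants. By~\eqref{eq:det}, the integrals of $\beta^2$ and $y$ over this interval are bounded. Thus $1+y(t)\le C(1+y(t'))$ for $\tau_{n-1}<t'<t$, and averaging over $t'$ gives
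\[
\beta_t^2\le C(1+y(t))\le\frac C{t-\tau_{n-1}}.
\]
We can therefore apply~\eqref{eq:grad} with $R=\frac12\sqrt{t-\tau_{n-1}}$. If $k_0=0$, then $c=0$, and we apply it to $\tilde\rho-1$ using~\eqref{eq:decay}. Otherwise we apply it to $\tilde\rho$ and absorb $e^{\lambda T}$ into the constant. In both cases
\[
\int_{\tau_n}^{\tau_{n+1}}\norm{\nabla\log\rho_t}_\infty^2\Id t\le Ce^{-\lambda\tau_{n-1}}\int_{\tau_n}^{\tau_{n+1}}\frac{\mathrm dt}{t-\tau_{n-1}}\le Ce^{-\lambda\tau_{n-1}}\log\frac2{\theta_{n-1}}.
\]
The asserted bound follows with $\Sigma=\sum_{n\ge0}e^{-\lambda\tau_n}\log(2/\theta_n)$.

\emph{Step 3: exponential moments.} Fix $\alpha>0$. By dominated convergence there is $\alpha'>0$ such that $Z_n=\alpha\log(2/\theta_n)-\alpha'\theta_n$ satisfies $\E e^{Z_n}\le1$. By Jensen's inequality, $\E e^{zZ_n}\le1$ for all $z\in[0,1]$. Since $Z_n$ is independent of $\theta_0,\dots,\theta_{n-1}$, we obtain
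\[
\E\exp\sum_{n\le n_0}e^{-\lambda\tau_n}Z_n\le1\qquad\text{for every }n_0.
\]
Finally $\sum_ne^{-\lambda\tau_n}\theta_n\le e^\lambda/\lambda$, so $\E e^{\alpha\Sigma}\le\exp(\alpha'e^\lambda/\lambda)$.
\end{proof}

\section{Relative entropy in the smooth case}\label{sec:smooth}
We keep the mollified data and fix a realization of $W$. In this section, constants depend only on $d$, $\delta$ and an upper bound for $\norm V_\infty$. Put
\[
s=\nabla\log\rho_t,\qquad \ell_t=\norm{k_0}_\infty+\norm{s}_\infty,\qquad L_t=\int_0^t\ell_\tau^2\Id\tau.
\]
Let $F^r=\rho^{r,N}/\rho^{\otimes r}$ and $F=F^N$. We write $\av\cdot$ for the integral and $\norm\cdot_q$ for the $L^q$-norm with respect to $Q=\rho_t^{\otimes N}$. The function $F$ is symmetric, and $F^r$ is its conditional expectation given $x_1,\dots,x_r$.

Define the centred kernel $\bar k(x,y)=k(x-y)-u(x)$. Integration by parts in $y$ gives
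\begin{equation}\label{eq:IBP}
\int f(y)\bar k(x,y)\rho(y)\Id y=\int\big[V(x-y)\nabla f(y)+\kappa(x,y)f(y)\big]\rho(y)\Id y,
\end{equation}
where
\[
\kappa(x,y)=k_0(x-y)+V(x-y)s(y)-u(x).
\]
The choice $f=1$ shows that $\kappa$ is centred in $y$. Hence $|u|+|\kappa|\le C\ell$. We write $\bar k_0$, $\bar k_1$ and $\kappa_1$ for the same objects built from $k_0$ or $k_1$ alone.

\begin{lemma}\label{lem:evolution}
Let $\Phi$ be smooth and convex on $(0,\infty)$, and let $\Psi(z)=z\Phi'(z)-\Phi(z)$. Then
\[
\ddt\av{\Phi(F^r)}\le-\frac\delta2\av{\Phi''(F^r)|\nabla F^r|^2}+|A_r|+|B_r|,
\]
where $B_N=0$ and
\begin{align*}
A_r&=\frac1N\sum_{i\le r}\Big\langle\nabla_i\Psi(F^r)\cdot\Big(\sum_{j\le r,\,j\ne i}\bar k(x_i,x_j)-u(x_i)\Big)\Big\rangle,\\
B_r&=\sum_{i\le r}\av{F\,\nabla_i\Phi'(F^r)\cdot\bar k(x_i,x_N)},\qquad r<N.
\end{align*}
\end{lemma}

\begin{proof}
As explained after Definition~\ref{def:sol}, we may compute as if $\nu=0$. Let
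\[
R_i=\frac1N\sum_{j\ne i}k(x_i-x_j)-u(x_i)=\frac1N\Big(\sum_{j\ne i}\bar k(x_i,x_j)-u(x_i)\Big).
\]
The marginal $\rho^{r,N}$ solves the equation of $\rho^{\otimes r}$ with the additional source term $\sum_{i\le r}\nabla_i\cdot\int R_i\rho^N\Id x_{r+1}\cdots\mathrm dx_N$. Since $\nabla\Psi(F^r)=F^r\nabla\Phi'(F^r)$, integration by parts gives
\begin{align*}
\ddt\av{\Phi(F^r)}&=\int\Phi'(F^r)\,\partial_t\rho^{r,N}-\int\Psi(F^r)\,\partial_t\rho^{\otimes r}\\
&=-\sum_{i\le r}\av{\Phi''(F^r)\nabla_iF^r\cdot a(x_i)\nabla_iF^r}-\sum_{i\le r}\av{F\,\nabla_i\Phi'(F^r)\cdot R_i}.
\end{align*}
By symmetry, the last sum equals $A_r+\frac{N-r}NB_r$.
\end{proof}

We first treat $A_r$, the interaction among the first $r$ particles. Only first derivatives of $\rho$ enter.

\begin{lemma}\label{lem:inner}
There is a function $\eta_r\ge0$ on $E^r$ with $\norm{\eta_r}_q\le Cq$ for all $q\ge1$, such that for every $\Phi$
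\[
|A_r|\le\frac rN\Big(\ell\,\av{|\nabla\Psi(F^r)|\sqrt{\eta_r}}+\ell^2\av{|\Psi(F^r)|\,\eta_r}\Big).
\]
\end{lemma}

\begin{proof}
Put $f=\Psi(F^r)$, and let $\mathsf E_i$ denote integration in $x_i$ against $\rho$. Fix $i\ne j$. The field $\bar k_1(\cdot,y)$ is divergence free, so
\[
\av{\nabla_if\cdot\bar k_1(x_i,x_j)}=\av{\nabla_i(f-\mathsf E_if)\cdot\bar k_1(x_i,x_j)}=-\av{(f-\mathsf E_if)\,s(x_i)\cdot\bar k_1(x_i,x_j)}.
\]
Apply~\eqref{eq:IBP} in the variable $x_j$. The operator $1-\mathsf E_i$ is self-adjoint and commutes with $\nabla_j$, so the last expression equals
\[
-\av{\nabla_jf\cdot\zeta(x_i,x_j)}-\av{f\,\vartheta(x_i,x_j)},
\]
where
\[
\zeta(x_i,x_j)=(1-\mathsf E_i)\big[V(x_i-x_j)^{\mathrm T}s(x_i)\big],\qquad
\vartheta(x_i,x_j)=(1-\mathsf E_i)\big[s(x_i)\cdot\kappa_1(x_i,x_j)\big].
\]
The kernel $\zeta$ is centred in its first variable, and $|\zeta|\le C\ell$. The kernel $\vartheta$ is centred in each variable, and $|\vartheta|\le C\ell^2$. Summing over $i$ and $j$ gives $NA_r=\av{\nabla f\cdot Z}-\av{f\Theta}$ with
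\[
Z_i=\sum_{j\le r,\,j\ne i}\big(\bar k_0(x_i,x_j)-\zeta(x_j,x_i)\big)-u(x_i),\qquad
\Theta=\sum_{i,j\le r,\,i\ne j}\vartheta(x_i,x_j).
\]
By~\eqref{eq:LLN}, $\norm{|Z|^2}_q\le\sum_i\norm{Z_i}_{2q}^2\le Cq\ell^2r^2$ and $\norm\Theta_q\le Cq\ell^2r$. Take $\eta_r=\ell^{-2}(r^{-2}|Z|^2+r^{-1}|\Theta|)$, or $\eta_r=0$ if $\ell=0$.
\end{proof}

This leads to the global estimate.

\begin{proposition}\label{prop:renyi}
There is a constant $C_1$ such that, with $q_t=e^{C_1L_t}$ and $p_t=1+1/q_t$,
\[
\av{F_t^{p_t}}\le e,\qquad\int_0^t\frac{D_\tau}{q_\tau}\Id\tau\le\frac{4e}\delta,\qquad\text{where }D_t=\av{F_t^{p_t-2}|\nabla F_t|^2}.
\]
In particular, $H_N(t)\le q_t$.
\end{proposition}

\begin{proof}
Let $p=p_t\in(1,2]$ be absolutely continuous in time with $p_0=2$. Put $M=\av{F^p}$, so that $M\ge1$ and $M(0)=1$. Use Lemmas~\ref{lem:evolution} and~\ref{lem:inner} with $r=N$, $\Phi(z)=z^p$ and $\Psi(z)=(p-1)z^p$. Young's inequality gives
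\[
M'+\frac\delta4(p-1)D\le p'\av{F^p\log F}+C(p-1)\ell^2\av{F^p\eta_N}.
\]
Apply~\eqref{eq:subexp} to the probability measure $F^pQ/M$. Since
\[
0\le\av{F^p\log(F^p/M)}\le2\av{F^p\log F},
\]
we get $\av{F^p\eta_N}\le C(M+\av{F^p\log F})$. Hence there is a constant $C_1$, not depending on the choice of $p$, such that
\[
M'+\frac\delta4(p-1)D\le\big(p'+C_1(p-1)\ell^2\big)\av{F^p\log F}+C_1(p-1)\ell^2M.
\]
For $p=1+e^{-C_1L_t}$ the first term on the right vanishes, and the second equals $-p'M$. Thus $M\le e^{2-p}\le e$, and integration in time bounds the dissipation. Finally, Jensen's inequality gives $H_N=q\av{F\log F^{p-1}}\le q\log M\le q$.
\end{proof}

From now on $p$, $q$ and $D$ are those of Proposition~\ref{prop:renyi}. For the marginals we use
\[
\Phi(z)=(1+z)\log\frac{1+z}2-(z-1),\qquad\Phi'(z)=\log\frac{1+z}2,\qquad\Phi''(z)=\frac1{1+z}.
\]
This function is comparable to $z\log z-z+1$, but its second derivative is bounded near zero. More precisely,
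\begin{equation}\label{eq:Phi}
z\log z-z+1\le4\Phi(z),\qquad(z-1)^2\le4(1+z)\Phi(z),\qquad|\Phi'(z)|,\,|\Psi(z)|\le|z-1|.
\end{equation}
The first two inequalities follow from Taylor's formulas
\[
\frac{z\log z-z+1}{(z-1)^2}=\int_0^1\frac{(1-\theta)\Id\theta}{1+\theta(z-1)},\qquad
\frac{\Phi(z)}{(z-1)^2}=\int_0^1\frac{(1-\theta)\Id\theta}{2+\theta(z-1)}.
\]
Indeed, for $z\ge1$ the first integrand is at most twice the second. For $z<1$ the first integral is at most $1$ and the second is at least $1/4$. The remaining inequalities hold because $\Phi'(1)=\Psi(1)=0$ and $\Phi'',\Psi'\in[0,1]$. We put
\[
h_r=\av{\Phi(F^r)},\qquad G=\Phi'(F^r),\qquad I_r=\av{\Phi''(F^r)|\nabla F^r|^2}=\av{(1+F^r)|\nabla G|^2}.
\]

The next lemma replaces the hierarchy. It estimates $B_r$ without using the marginal of order $r+1$.

\begin{lemma}\label{lem:outer}
Let $r\le N/2$ and $v=k*(\rho^{1,N}-\rho)$. Then
\[
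\Big|B_r-\sum_{i\le r}\av{\nabla_iG\cdot v(x_i)}\Big|\le C\,\frac rN\sqrt{I_r}\,\big(q\sqrt D+q^{3/2}\ell\big).
\]
\end{lemma}

\begin{proof}
We may assume that $\nabla G$ does not vanish identically. Write $Y=(x_1,\dots,x_r)$.

\emph{Step 1: centring.} By~\eqref{eq:IBP} in the variable $x_N$,
\[
B_r=\av{\nabla_NF\cdot f_1(Y,x_N)+F\,f_2(Y,x_N)},
\]
where
\[
f_1(Y,y)=\sum_{i\le r}V(x_i-y)^{\mathrm T}\nabla_iG(Y),\qquad f_2(Y,y)=\sum_{i\le r}\nabla_iG(Y)\cdot\kappa(x_i,y).
\]
The function $f_2$ is centred in $y$, and
\begin{equation}\label{eq:envelope}
|f_1|\le C\sqrt r\,|\nabla G(Y)|,\qquad|f_2|\le C\ell\sqrt r\,|\nabla G(Y)|.
\end{equation}
Split each $f_l$ into its average over $Y$ and a remainder $f_l^\circ$. The averages depend only on $x_N$, so in their contribution $F$ may be replaced by $F^1(x_N)$. By~\eqref{eq:IBP}, that contribution equals $\sum_i\av{\nabla_iG\cdot v(x_i)}$. It remains to bound
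\[
B^\circ=\av{\nabla_NF\cdot f^\circ_1(Y,x_N)+F\,f^\circ_2(Y,x_N)}.
\]

\emph{Step 2: averaging over blocks.} Let $n=\lfloor N/(2r)\rfloor\ge N/(4r)$. Split the first $nr$ coordinates into blocks $Y_1,\dots,Y_n$ of size $r$. Let $\mathcal J$ be the set of the remaining $n'\ge N/2$ indices, and put
\[
S_l(y)=\sum_{b=1}^nf_l^\circ(Y_b,y),\qquad l=1,2.
\]
Since $F$ is symmetric,
\[
B^\circ=\frac1{nn'}\Big\langle\sum_{j\in\mathcal J}\nabla_jF\cdot S_1(x_j)+F\sum_{j\in\mathcal J}S_2(x_j)\Big\rangle.
\]
The Cauchy--Schwarz inequality and $\av{F^p}\le e$ give
\begin{equation}\label{eq:CS}
|B^\circ|\le\frac1{nn'}\Big(\sqrt D\,\av{F^{2-p}K_1}^{1/2}+\sqrt e\,\av{F^{2-p}K_2}^{1/2}\Big),
\end{equation}
where
\[
K_1=\sum_{j\in\mathcal J}|S_1(x_j)|^2,\qquad K_2=\Big|\sum_{j\in\mathcal J}S_2(x_j)\Big|^2.
\]

\emph{Step 3: self-normalization.} Define
\[
U=n\av{|\nabla G|^2}+\sum_{b=1}^n|\nabla G(Y_b)|^2,\qquad\widehat Q=\frac U{\av U}\,Q.
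\]
Then $\av{FU}=nI_r$ and $\av U\le2nI_r$. Since $(2-p)+1/q=1$, H\"older's inequality gives
\begin{equation}\label{eq:Holder}
\av{F^{2-p}K_l}\le\av{FU}^{2-p}\av{U(K_l/U)^q}^{1/q}\le2nI_r\norm{K_l/U}_{L^q(\widehat Q)}.
\end{equation}
The function $U$ depends only on the blocks. Hence, under $\widehat Q$, the variables $x_j$, $j\in\mathcal J$, are still i.i.d.\ with law $\rho$ and independent of the blocks. Apply Lemma~\ref{lem:self} for fixed $x_j$, with $\gamma=|\nabla G|$. By~\eqref{eq:envelope},
\[
\norm{S_1(x_j)/\sqrt U}_{L^{2q}(\widehat Q)}\le Cq\sqrt r,\qquad
\norm{S_2(x_j)/\sqrt U}_{L^{2q}(\widehat Q)}\le Cq\ell\sqrt r.
\]
Given the blocks, the variables $S_2(x_j)/\sqrt U$ are independent and centred. The triangle inequality for $K_1$ and~\eqref{eq:Rio} for $K_2$ therefore yield
\[
\norm{K_1/U}_{L^q(\widehat Q)}\le Cq^2n'r,\qquad\norm{K_2/U}_{L^q(\widehat Q)}\le Cq^3\ell^2n'r.
\]
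Insert these bounds into~\eqref{eq:Holder} and~\eqref{eq:CS}, and use $r/(nn')\le8r^2/N^2$.
\end{proof}

\begin{theorem}\label{thm:smooth}
For mollified data, almost surely, for all $T>0$ and $1\le r\le N$,
\[
\sup_{0\le t\le T}H_r(t)\le Ce^{CL_T}\frac{r^2}{N^2},\qquad C=C(d,\delta,\norm V_\infty).
\]
\end{theorem}

\begin{proof}
If $r>N/2$, then $H_r\le H_N\le4q_Tr^2/N^2$ by Proposition~\ref{prop:renyi}. Let $r\le N/2$. By~\eqref{eq:Phi} we have $H_r\le4h_r$, so it suffices to bound $h_r$.

The exponent conjugate to $p$ is at most $2q$. H\"older's inequality and Proposition~\ref{prop:renyi} give $\av{F\eta_r}\le Cq$ and $\av{(1+F)\eta_r^2}\le Cq^2$. Since $\nabla\Psi(F^r)=F^r\nabla G$, Lemma~\ref{lem:inner} and~\eqref{eq:Phi} imply
\[
|A_r|\le C\frac rN\,q\big(\ell\sqrt{I_r}+\ell^2\sqrt{h_r}\big).
\]
Put $\mathcal E_t=q_t^2D_t+q_t^3\ell_t^2$. Proposition~\ref{prop:renyi} gives $\int_0^T\mathcal E_t\Id t\le Ce^{CL_T}$. Lemmas~\ref{lem:evolution} and~\ref{lem:outer}, with Young's inequality, give
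\begin{equation}\label{eq:closed}
h_r'+\frac\delta4I_r\le\ell^2h_r+C\mathcal E_t\frac{r^2}{N^2}+\Big|\sum_{i\le r}\av{\nabla_iG\cdot v(x_i)}\Big|.
\end{equation}
Write $v=v_0+v_1$ with $v_j=k_j*(\rho^{1,N}-\rho)$. We have $\av{|F^1-1|}\le\sqrt{8h_1}$ and $\av{|\nabla F^1|}\le\sqrt{2I_1}$. Hence~\eqref{eq:IBP} gives
\begin{equation}\label{eq:v}
\norm{v_0}_\infty\le C\ell\sqrt{h_1},\qquad\norm{v_1}_\infty\le C\big(\sqrt{I_1}+\ell\sqrt{h_1}\big).
\end{equation}

First let $r=1$. The field $v_1$ is divergence free, so $\av{\nabla G\cdot v_1}=-\av{G\,s\cdot v_1}$. Since $|G|\le|F^1-1|$, we obtain
\[
|\av{\nabla G\cdot v}|\le C\ell\sqrt{h_1}\big(\sqrt{I_1}+\ell\sqrt{h_1}\big)\le\frac\delta8I_1+C\ell^2h_1.
\]
As $h_1(0)=0$, Gronwall's lemma in~\eqref{eq:closed} yields
\begin{equation}\label{eq:one}
\sup_{t\le T}h_1(t)+\int_0^TI_1\Id t\le\frac{Ce^{CL_T}}{N^2}.
\end{equation}

For general $r$, by~\eqref{eq:v}, the last term in~\eqref{eq:closed} is at most
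\[
\sqrt{rI_r}\,\norm v_\infty\le\frac\delta4I_r+Cr(I_1+\ell^2h_1).
\]
By~\eqref{eq:one}, the time integral of $r(I_1+\ell^2h_1)$ is at most $Ce^{CL_T}r/N^2$. A second application of Gronwall's lemma completes the proof.
\end{proof}

\section{Stability for the stochastic PDEs}\label{sec:stability}
We return to the data of Assumption~\ref{ass:S}, and we write $\rho^\epsilon$ and $\rho^{N,\epsilon}$ for the solutions with mollified data. All arguments in this section are pathwise. Constants may depend on $T$ and $M_T$.

\begin{lemma}\label{lem:stab1}
Equation~\eqref{eq:FP} has a unique solution $\rho$. Almost surely, $\rho^\epsilon\to\rho$ in $C([0,T];L^1(E))$ for every $T$.
\end{lemma}

\begin{proof}
Let $g$ and $g'$ be the solutions of~\eqref{eq:g} for the parameters $\epsilon$ and $\epsilon'$. Their difference $f=g-g'$ solves
\[
\partial_tf=\tilde a:\nabla^2f+b\cdot\nabla f+cf+(b-b')\cdot\nabla g'+(c-c')g'.
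\]
As in~\eqref{eq:beta},
\[
|b-b'|+|c-c'|\le C\norm{J^\epsilon*\rho^\epsilon-J^{\epsilon'}*\rho^{\epsilon'}}_{W^{1,1}}\le C\norm f_{H^1(\varpi)}+C(\epsilon+\epsilon')\norm g_{H^2(\varpi)}.
\]
By Lemma~\ref{lem:score}, the functions $b$, $c$, $g'$ and $\nabla g'$ are bounded. Testing with $f\varpi$ gives
\[
\ddt\norm f_{L^2(\varpi)}^2+C^{-1}\norm{\nabla f}_{L^2(\varpi)}^2\le C\norm f_{L^2(\varpi)}^2+C(\epsilon+\epsilon')^2\norm g_{H^2(\varpi)}^2.
\]
The last norm is square integrable in time, uniformly in $\epsilon$, and the initial values converge uniformly. So the family $g$ is Cauchy in $C([0,T];L^2(\varpi))\cap L^2(0,T;H^1(\varpi))$, and the coefficients $b$ and $c$ converge in $L^2(0,T;L^\infty)$. The limit inherits the bounds of Lemma~\ref{lem:score} and defines a solution.

The same estimate applies with $\epsilon'=0$ when $g'$ comes from an arbitrary solution in the sense of Definition~\ref{def:sol}. This proves uniqueness.
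\end{proof}

\begin{lemma}\label{lem:stab2}
Equation~\eqref{eq:Liouville} has a unique solution $\rho^N$. Almost surely, $\rho^{N,\epsilon}\to\rho^N$ in $C([0,T];L^2(E^N))$ for every $T$.
\end{lemma}

\begin{proof}
By~\eqref{eq:form}, the operators $\cL^{N,\epsilon}$ and $\cL^N$ are bounded from $H^1$ to $H^{-1}$, uniformly in $\epsilon$. The part containing $k_1$ is antisymmetric, so
\[
-\int f\,\cL^{N,\epsilon}f\ge\frac\delta4\norm{\nabla f}_{L^2}^2-C_N\norm f_{L^2}^2,
\]
and likewise for $\cL^N$. Conjugation by the flow preserves these properties up to constants. Lions' theorem on parabolic equations given by bounded coercive forms~\cite[Chapter~3]{LM72} gives existence and uniqueness.

For $f\in C_c^\infty$ we have $\nabla_i\cdot(k_1^\epsilon(x_i-x_j)f)=k_1^\epsilon(x_i-x_j)\cdot\nabla_if$. Since $V^\epsilon\to V$ and $k_0^\epsilon\to k_0$ in $L^2_{\mathrm{loc}}$, it follows that $\cL^{N,\epsilon}f\to\cL^Nf$ in $H^{-1}$. By density this holds for all $f\in H^1$. Dominated convergence then gives $(\cL^{N,\epsilon}-\cL^N)\rho^N\to0$ in $L^2(0,T;H^{-1})$. The initial values converge in $L^2$, and the energy estimate for $\tilde\rho^{N,\epsilon}-\tilde\rho^N$ proves the claim.
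\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass:S} hold, and let $\rho$ and $\rho^N$ be the solutions of~\eqref{eq:FP} and~\eqref{eq:Liouville}. Then $\rho^N_t$ is a probability density. For every $T<\infty$ there is an almost surely finite random variable $\Xi_T$ such that, almost surely,
\[
\sup_{0\le t\le T}\cH(\rho_t^{r,N}\,|\,\rho_t^{\otimes r})\le\Xi_T\,\frac{r^2}{N^2}\qquad\text{for all }1\le r\le N.
\]
Moreover:
\begin{enumerate}
\item If $E=\T^d$, then $\Xi_T$ has finite moments of all orders.
\item If $E=\T^d$ and $k_0=0$, the estimate also holds for $T=\infty$, and $\Xi_\infty$ has finite moments of all orders.
\item If $\nu=0$, these constants are deterministic.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:smooth} and Lemma~\ref{lem:score}, the estimate holds for mollified data with a constant $\Xi_T$ that depends only on the original data, $T$ and $M_T$. On the torus, Lemma~\ref{lem:torus} allows us to take $\Xi_T=Ce^{C(1+\Sigma)}$, also for $T=\infty$ if $k_0=0$. This variable has all moments. If $\nu=0$, then $M_T$ and $\Sigma$ are deterministic.

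Fix $t$ and $N$. By Lemma~\ref{lem:stab1}, the measures $(\rho_t^\epsilon)^{\otimes N}$ are tight as $\epsilon\to0$. The entropy of $\rho^{N,\epsilon}_t$ relative to them is bounded. So~\eqref{eq:DV}, applied to multiples of indicator functions, shows that the measures $\rho_t^{N,\epsilon}$ are tight as well. By Lemma~\ref{lem:stab2}, they converge in $L^1$ to $\rho^N_t$, which is therefore a probability density. All marginals converge, and lower semicontinuity of the relative entropy gives the estimate.
\end{proof}

Pinsker's inequality gives the corresponding $L^1$-estimate.

\begin{corollary}
In the setting of Theorem~\ref{thm:main}, almost surely,
\[
\sup_{0\le t\le T}\norm{\rho_t^{r,N}-\rho_t^{\otimes r}}_{L^1(E^r)}\le\sqrt{2\Xi_T}\,\frac rN.
\]
\end{corollary}

\begin{remark}
A general kernel in Assumption~\ref{ass:S} is only a distribution, and $\rho^N$ is the limit of the conditional laws of the mollified particle systems. For the Biot--Savart kernel, the mean value property gives $k*J^\epsilon=k$ outside the ball of radius $\epsilon$. Hence $\rho^N$ is the conditional density of the vortex system itself whenever that system has a strong solution without collisions. For its well-posedness on $\T^2$ with transport noise, see~\cite{SZ24}.
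\end{remark}

\section{Conditional propagation of chaos for bounded kernels}\label{sec:bounded}
In this section Assumption~\ref{ass:B} holds. We describe each particle by its initial position and its idiosyncratic driving path. In these variables the common noise is only a parameter.

Fix $T<\infty$. Let $\mathcal X=\R^d\times C([0,T];\R^m)$, with points $\xi=(z,\widehat B)$ and canonical filtration $(\cG_t)$. Let $\Pi$ be the product of $\rho_0$ and Wiener measure. The equation without drift,
\[
\mathrm dZ=\sigma(t,Z)\Id\widehat B+\nu(t,Z)\Id W,\qquad Z_0=z,
\]
has a unique strong solution $Z_t=\Gamma_t(\xi,W)$, and we choose $\Gamma$ progressively measurable. Let $\sigma^+=\sigma^{\mathrm T}(\sigma\sigma^{\mathrm T})^{-1}$. For a path $w$, define
\[
b_t^w(\xi,\xi')=-\sigma^+(t,\Gamma_t(\xi,w))\,k\big(\Gamma_t(\xi,w)-\Gamma_t(\xi',w)\big).
\]
Then $|b^w|\le K:=\delta^{-1/2}\sup|k|$. Consider the equations
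\begin{align}
\mathrm d\widehat B^i&=\frac1N\sum_{j=1}^Nb_t^w(\xi^i,\xi^j)\Id t+\mathrm dB^i,\qquad i\le N,\label{eq:frozenN}\\
\mathrm d\widehat B&=\int b_t^w(\xi,\xi')\,\mu^w(\mathrm d\xi')\Id t+\mathrm dB,\qquad\mu^w=\mathrm{Law}(\xi),\label{eq:frozen}
\end{align}
where $\widehat B^i$ and $\widehat B$ start at zero and the initial positions are i.i.d.\ with law $\rho_0$. By Girsanov's theorem,~\eqref{eq:frozenN} has a unique law $P^w$ on $\mathcal X^N$.

\begin{lemma}\label{lem:freeze}
Equation~\eqref{eq:frozen} has a unique solution $\mu^w$. Equations~\eqref{eq:particles} and~\eqref{eq:MV} have weak solutions. For any such solutions, the conditional laws of $(X^1,\dots,X^N)$ and $Y$ given $W=w$ are, for almost every $w$, the images of $P^w$ and $\mu^w$ under $\Gamma(\cdot,w)$, applied to each particle.
\end{lemma}

\begin{proof}
We use the fixed point argument of~\cite{Lac18}. Let $\Lambda\mu$ be the law obtained by putting a given $\mu$ in the drift of~\eqref{eq:frozen}, and let $\norm\cdot_t$ be the total variation norm on $\cG_t$. The theorems of Pinsker and Girsanov give
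\[
\norm{\Lambda\mu-\Lambda\mu'}_t^2\le K^2\int_0^t\norm{\mu-\mu'}_\tau^2\Id\tau.
\]
Picard iteration yields a unique fixed point $\mu^w$. It is measurable in $w$, and its restriction to $\cG_t$ depends only on $w|_{[0,t]}$.

Take a solution of~\eqref{eq:particles}. Put $\widehat B^i=B^i+\int_0^\cdot\theta^i\Id t$, where
\[
\theta^i_t=-\sigma^+(t,X^i_t)\frac1N\sum_jk(X^i_t-X^j_t).
\]
Then $X^i$ solves the equation without drift driven by $(\widehat B^i,W)$. Under an equivalent measure, $\widehat B^1,\dots,\widehat B^N,W$ are independent Brownian motions. Hence $X^i=\Gamma(\xi^i,W)$ with $\xi^i=(X_0^i,\widehat B^i)$. The law of $(\xi^1,\dots,\xi^N,W)$ has the density
\[
\exp\sum_i\Big(\int_0^T\theta^i\cdot\mathrm d\widehat B^i-\frac12\int_0^T|\theta^i|^2\Id t\Big),\qquad\theta^i_t=\frac1N\sum_jb_t^W(\xi^i,\xi^j),
\]
with respect to the product of $\Pi^{\otimes N}$ and Wiener measure. This expression contains no integral against $W$. For almost every fixed $w$ it equals $\mathrm dP^w/\mathrm d\Pi^{\otimes N}$, as one sees by approximating the integrands by simple ones. So $P^w$ is the conditional law of $(\xi^1,\dots,\xi^N)$.

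The same argument applied to a solution of~\eqref{eq:MV} shows that the conditional law of $\xi$ is a fixed point of $\Lambda$, and hence equals $\mu^w$. Conversely, these densities define weak solutions on the canonical space.
\end{proof}

\begin{theorem}\label{thm:bounded}
Let Assumption~\ref{ass:B} hold. There is a constant $C$, depending only on $m$, such that almost surely, for all $t\le T$ and $1\le r\le N$,
\[
\cH\Big(\mathrm{Law}\big((X^1,\dots,X^r)|_{[0,t]}\,\big|\,W\big)\;\Big|\;\mathrm{Law}\big(Y|_{[0,t]}\,\big|\,W\big)^{\otimes r}\Big)\le\big(e^{CK^2t}-1\big)\frac{r^2}{N^2},
\]
where $K^2=\sup|k|^2/\delta$. In particular, $H_r(t)$ satisfies the same bound.
\end{theorem}

\begin{proof}
Fix $w$ and drop it from the notation. From here on we follow~\cite{Lac23}. Let $\cG^r_t$ be generated by $\xi^1,\dots,\xi^r$ up to time $t$, and let $\mathsf H_r(t)$ be the entropy of $P$ relative to $\mu^{\otimes N}$ on $\cG^r_t$. By Lemma~\ref{lem:freeze}, it suffices to bound $\mathsf H_r$. Put
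\[
\bar b_{ij}=b_t(\xi^i,\xi^j)-\int b_t(\xi^i,\cdot)\Id\mu.
\]
In the filtration $(\cG^r_t)$, the drift of $\widehat B^i$ is the conditional expectation of its drift in~\eqref{eq:frozenN}. Girsanov's theorem and exchangeability give, for almost every $t$,
\[
\mathsf H_r'=\frac r2\,\E_P\Big|\frac1N\sum_{j\le r}\bar b_{1j}+\frac{N-r}N\,\E_P\big[\bar b_{1,r+1}\,\big|\,\cG^r_t\big]\Big|^2,
\]
where the second term is absent for $r=N$. By~\eqref{eq:LLN} and~\eqref{eq:subexp},
\[
\E_P\Big|\sum_{j\le r}\bar b_{1j}\Big|^2\le CK^2r(1+\mathsf H_r).
\]
Pinsker's inequality and the chain rule for the entropy give
\[
\E_P\big|\E_P[\bar b_{1,r+1}\,|\,\cG_t^r]\big|^2\le2K^2(\mathsf H_{r+1}-\mathsf H_r).
\]
Therefore
\[
\mathsf H_r'\le CK^2\frac{r^2}{N^2}(1+\mathsf H_r)+2K^2r(\mathsf H_{r+1}-\mathsf H_r)\mathbf 1_{r<N}.
\]
Let $y_r=N^2\mathsf H_r/r^2$ and $y=\max_ry_r$, so that $\mathsf H_r\le y$. For almost every $t$ we have $y'=y_r'$ at a maximizing index $r$. At such an index,
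\[
y_r'\le CK^2(1+y)+2K^2\,\frac{2r+1}r\,y\le(C+6)K^2(1+y).
\]
Since $y(0)=0$, the claim follows.
\end{proof}

We close with an example showing that the order is optimal.

\begin{proposition}\label{prop:optimal}
Let $d=1$, $k(z)=\sin z$ and $\sigma=1$. Let $\nu$ be constant and let $\rho_0$ be uniform on $[0,2\pi]$. For every $t>0$ there is $c_t>0$ such that, almost surely,
\[
H_r(t)\ge c_t\frac{r^2}{N^2}\qquad\text{for all }2\le r\le N.
\]
The same holds for the system taken modulo $2\pi$, which after rescaling satisfies Assumption~\ref{ass:S}.
\end{proposition}

\begin{proof}
Projection decreases entropy, so it suffices to work modulo $2\pi$. There $\rho_t$ is uniform, and the differences $X^i-X^j$ are independent of $W$.

Let $R=N^{-2}\sum_{i,j}\cos(x_i-x_j)$. The drift of $X^i$ is $\frac N2\partial_iR$, and $\frac12\Delta R=-(R-\frac1N)$. Put $\chi(t)=\E\cos(X_t^1-X_t^2)$, so that $\E R=\frac1N+\frac{N-1}N\chi$. It\^o's formula gives
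\[
\chi'=-\chi+\frac2{N(N-1)}\,\E S_t^2,\qquad S_t=\sum_j\sin(X_t^1-X_t^j),\qquad\chi(0)=0.
\]
Under the uniform product law, $S^2$ has mean $(N-1)/2$ and second moment at most $C(N-1)^2$. By the Paley--Zygmund inequality, $S^2\ge(N-1)/4$ with probability at least some universal $c>0$. By Theorem~\ref{thm:bounded} and Pinsker's inequality, $\P(S_t^2\ge(N-1)/4)\ge c/2$ for $t\le t_0$, with $t_0>0$ independent of $N$. Hence $\chi(t)\ge c_t'/N$ for every $t>0$, with some $c'_t>0$.

Now let $\Theta=r^{-1}\sum_{i,j\le r,\,i\ne j}\cos(x_i-x_j)$. Under the uniform product law, $\Theta$ is centred, and $\norm\Theta_q\le Cq$ by~\eqref{eq:LLN}. So its logarithmic moment generating function is at most $C\lambda^2$ for $0\le\lambda\le1/C$. Inequality~\eqref{eq:DV} gives
\[
H_r(t)\ge\lambda(r-1)\frac{c'_t}N-C\lambda^2.
\]
Take $\lambda$ to be a sufficiently small multiple of $r/N$.
\end{proof}

\appendix
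\section{A moment bound for self-normalized sums}

\begin{lemma}\label{lem:self}
Let $Y_1,\dots,Y_n$ be i.i.d. Let $f$ and $\gamma$ be real functions with $|f|\le\gamma$ and $0<v:=n\,\E\gamma(Y_1)^2<\infty$. Put
\[
S=\sum_{b=1}^n\big(f(Y_b)-\E f(Y_b)\big),\qquad U=v+\sum_{b=1}^n\gamma(Y_b)^2,\qquad\widehat\P=\frac U{2v}\,\P.
\]
Then $\norm{S/\sqrt U}_{L^q(\widehat\P)}\le Cq$ for all $q\ge1$, with a universal constant $C$.
\end{lemma}

\begin{proof}
Let $S'$ be the centred sum formed with $f\mathbf 1_{\{\gamma\le\sqrt v\}}$, and let $\Lambda$ be the number of indices $b$ with $\gamma(Y_b)>\sqrt v$. We have $n\,\E[\gamma\mathbf 1_{\{\gamma>\sqrt v\}}]\le\sqrt v$. The Cauchy--Schwarz inequality gives $|S|\le|S'|+\sqrt{\Lambda U}+\sqrt v$, so
\[
\frac{|S|}{\sqrt U}\le Z:=\frac{|S'|}{\sqrt v}+\sqrt\Lambda+1.
\]
Under $\P$, the sum $S'$ has variance at most $v$, and its terms are bounded by $2\sqrt v$. The variable $\Lambda$ is binomial with mean at most one. Bernstein's inequality therefore gives $\norm Z_{L^q(\P)}\le Cq$.

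Finally, $\widehat\P=\frac12\P+\frac1{2n}\sum_b\P_b$, where $\P_b$ is the product measure in which only the law of $Y_b$ is changed, by the density $\gamma^2/\E\gamma^2$. Changing one coordinate changes $Z$ by at most $3$. Hence $\norm Z_{L^q(\P_b)}\le\norm Z_{L^q(\P)}+3$ for every $b$, and the claim follows.
\end{proof}

\end{document}
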